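\documentclass{article}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathfrak d}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The parametric center problem for the Abel equation with trigonometric and complex polynomial coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Abel equation $y'=p(x)y^2+q(x)y^3$ has a parametric center on $[a,b]$ if, for every $\e$, all small solutions of $y'=p(x)y^2+\e q(x)y^3$ take equal values at $a$ and $b$. Pakovich proved that for real polynomials $p,q$ this happens exactly when their antiderivatives satisfy the composition condition. We prove the same for real trigonometric polynomials, which is the case arising from the center-focus problem of Poincar\'e, and for complex polynomials. For complex trigonometric polynomials the statement is true whenever $p$ contains both positive and negative frequencies, and we show by an example that it is false in general.
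\end{abstract}

\section{Introduction}

Consider the Abel differential equation
\begin{equation}\label{abel}
y'=p(x)y^2+q(x)y^3,
\end{equation}
where $p$ and $q$ are continuous, possibly complex-valued, functions on a segment $[a,b]$. One says that \eqref{abel} has a \emph{center} if $y(b)=y(a)$ for each solution with sufficiently small $y(a)$. The main case of interest is that of real trigonometric polynomials on $[0,2\pi]$, since a transformation of Cherkas \cite{Cher} reduces to it the center-focus problem for planar systems with homogeneous nonlinearities. Equations with polynomial coefficients serve as a model for this case.

Let $P$ and $Q$ be antiderivatives of $p$ and $q$. The simplest source of centers is the \emph{composition condition} of Alwash and Lloyd \cite{AL}:
\begin{equation}\label{cc}
P=\wt P\circ W,\qquad Q=\wt Q\circ W,\qquad W(a)=W(b).
\end{equation}
Under this condition the small solutions of \eqref{abel} are functions of $W$. Other centers exist, both for trigonometric \cite{Al} and for polynomial \cite{GGS} coefficients. Briskin, Fran\c coise and Yomdin \cite{BFY1,BFY2} proposed to study the centers that survive a rescaling of $q$. Equation \eqref{abel} has a \emph{parametric} (or \emph{persistent}) center if
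\begin{equation}\label{par}
y'=p(x)y^2+\e q(x)y^3
\end{equation}
has a center for every $\e\in\R$. Condition \eqref{cc} gives a parametric center, and the problem is to decide whether there are any others.

For $p,q\in\R[x]$, Pakovich \cite{Pa} proved that there are none. He derived \eqref{cc} from the equalities
\begin{equation}\label{mom}
\int_a^bP^i\,dQ=\int_a^bQ^i\,dP=0,\qquad i\ge0,
\end{equation}
which hold for every parametric center, by an argument that uses the reality of the coefficients. For complex polynomials the answer was known when $\deg p,\deg q\le10$ \cite{BPY}. For trigonometric polynomials \eqref{mom} does not imply \eqref{cc} \cite{CGM1,BPY}, so this approach is not available. In that case the composition condition has been obtained from stronger hypotheses, for instance that $y'=py^2+(\alpha p+\beta q)y^3$ has a center for all $\alpha,\beta$ \cite{CGM2}; see also the discussion in \cite{ABCM}. To our knowledge, both the trigonometric problem and the complex polynomial problem have remained open. We solve them here.

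\begin{theorem}\label{t1}
Let $p,q$ be real trigonometric polynomials. Equation \eqref{abel} has a parametric center on $[0,2\pi]$ if and only if \eqref{cc} holds for some $\wt P,\wt Q\in\R[x]$ and some real trigonometric polynomial $W$.
\end{theorem}

\begin{theorem}\label{t2}
Let $p,q\in\C[x]$. Equation \eqref{abel} has a parametric center on $[a,b]$ if and only if \eqref{cc} holds for some $\wt P,\wt Q,W\in\C[x]$.
\end{theorem}

It is natural to expect a common extension of these theorems to all complex trigonometric polynomials. This extension is false, although it holds under a mild restriction on $p$.

\begin{theorem}\label{t3}
Let $p,q$ be complex trigonometric polynomials in $\theta\in[0,2\pi]$.

a) Assume that $p$ contains a term $e^{\ii\nu\theta}$ with $\nu>0$ and a term with $\nu<0$. Then \eqref{abel} has a parametric center if and only if \eqref{cc} holds for some $\wt P,\wt Q\in\C[x]$ and some trigonometric polynomial $W$.

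b) For $P=e^{3\ii\theta}$, $Q=e^{-2\ii\theta}$, equation \eqref{abel} has a parametric center, but the composition condition fails.
\end{theorem}

Theorems \ref{t1}, \ref{t2} and \ref{t3}\,a) remain true with $y^m$, $m\ge3$, in place of $y^3$ (Remark \ref{rem}). We do not classify the parametric centers for which $p$ has frequencies of one sign only, and we do not treat general analytic coefficients.

Our proof uses all orders in $\e$, and does not rely on \cite{Pa} or on the solution of the moment problem. In Section 2 we replace \eqref{par} by a Fuchsian equation with the same holonomy. Its residues are formal vector fields $A_1,\dots,A_n$, one for each branch of $P^{-1}$. A parametric center gives a linear relation among them, and the Schlesinger equations provide derivations that preserve all relations. In Section 3 we show that this is impossible unless \eqref{cc} holds. Section 4 contains the example.

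Several ingredients come from earlier work. The monodromy group of $P$, and a graph encoding it, were applied to the first order in $\e$ in \cite{Chr,PM,PPZ}. For the monodromy of higher Melnikov functions see \cite{Gav,MNOP}. The Fuchsian model is a formal version of the construction of Lappo-Danilevsky \cite{LD}, and the elimination in Lemma \ref{sep} is in the spirit of Abel's method in web geometry \cite{PP}.

\section{Parametric centers and the Schlesinger equations}

\subsection{Reduction to two cases}

The substitution $w=P+1/y$ turns \eqref{par} into
\begin{equation}\label{w}
\frac{dw}{dx}=\frac{\e\,Q'(x)}{P(x)-w}.
\end{equation}
If $\gamma$ is a path and $z\notin P(\gamma)$, then \eqref{w} has a unique formal solution $w=z+\e w_1+\e^2w_2+\cdots$ along $\gamma$ which equals $z$ at the initial point. Its value $H_\gamma(z)$ at the endpoint is the \emph{holonomy} along $\gamma$. The coefficients of $H_\gamma$ are iterated integrals. They are holomorphic in $z$ and invariant under homotopies avoiding $P^{-1}(z)$. We have $H_{\gamma\gamma'}=H_{\gamma'}\circ H_\gamma$, where series of the form $z+O(\e)$ are composed by Taylor's formula.

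The Taylor coefficients of the map $y(a)\mapsto y(b)$ are polynomials in $\e$. Hence a parametric center means that $P(a)=P(b)$ and $H_{[a,b]}(z)=z$ for large $z$. The coefficient of $\e/z$ then gives $Q(a)=Q(b)$. In particular, in the trigonometric case $P$ and $Q$ are Laurent polynomials in $x=e^{\ii\theta}$.

\begin{theorem}\label{main}
Let $P$ be non-constant and $\C(P,Q)=\C(x)$. Assume that one of the following holds:
\begin{itemize}
\item[\rm(P)] $P,Q\in\C[x]$, and $\gamma$ is a segment joining distinct points $a,b\in\C$ with $P(a)=P(b)$;
\item[\rm(L)] $P,Q\in\C[x,x^{-1}]$, $P$ has poles at both $0$ and $\infty$, and $\gamma$ is the unit circle.
\end{itemize}
Then the identity $H_\gamma(z)=z$ does not hold for large $z$.
\end{theorem}

\begin{proof}[Deduction of Theorems \ref{t1}, \ref{t2} and \ref{t3}\,a)]
Only the necessity of \eqref{cc} requires proof. If $P$ is constant, take $W=Q$. Otherwise the set of poles of $P$ is $\{\infty\}$ in Theorem \ref{t2} and $\{0,\infty\}$ in the other two theorems, and it contains the poles of $Q$.

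By L\"uroth's theorem, $P=\wt P\circ W$ and $Q=\wt Q\circ W$ with rational $\wt P,\wt Q,W$ and $\C(\wt P,\wt Q)=\C(x)$. For large $z$, the holonomy of the pair $\wt P,\wt Q$ along the image of our path under $W$ is the identity. The function $\wt P$ has one or two poles, and these include the poles of $\wt Q$.

If there is one pole, place it at $\infty$. Then $\wt P,\wt Q$ are polynomials, and $W$ is a polynomial or a Laurent polynomial respectively. In the Laurent case \eqref{cc} holds. In the polynomial case $W(a)=W(b)$ by case (P) of Theorem \ref{main}.

If there are two poles, we may assume that $W=x^\nu$, $\nu\ge1$. The $\nu$-th iterate of $z+\e^m h(z)+\cdots$ is $z+\nu\e^m h(z)+\cdots$. So the holonomy of $\wt P,\wt Q$ along the unit circle is the identity, contrary to case (L).

Finally, let $p,q$ be real trigonometric polynomials. Since $W$ maps $\C^*$ onto $\C$, the ring $\C[W]$ consists of all Laurent polynomials in $\C(P,Q)$. It is therefore stable under $f(x)\mapsto\overline{f(1/\bar x)}$. Thus, on the unit circle, $\operatorname{Re}W$ and $\operatorname{Im}W$ are affine functions of $W$. Replacing $W$ by a non-constant one of them makes $W,\wt P,\wt Q$ real.
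\end{proof}

From now until the end of Section 3 we are in the setting of Theorem \ref{main}, and we assume for a contradiction that $H_\gamma(z)=z$ for large $z$.

\subsection{The Fuchsian model}

Put $X=\C$ in case (P) and $X=\C^*$ in case (L), and let $n\ge2$ be the degree of the map $P$. Let $c_1,\dots,c_r$ be the finite critical values of $P$, together with $P(a)$ in case (P). Choose a base point $x_*\in X$ with $P(x_*)\ne c_j$ for all $j$; in case (L) take it on $\gamma$. In case (P) fix a path $\alpha$ from $x_*$ to $a$.

Let $B$ be the universal covering of $\C\setminus\{c_1,\dots,c_r,P(x_*)\}$. The roots $x_1(z),\dots,x_n(z)$ of $P(x)=z$ are holomorphic functions on $B$. In case (L) we also put $x_0=0$, and sums over $k$ include $k=0$. A deck transformation $g$ permutes the roots: $x_i(gz)=x_{g(i)}(z)$. These permutations form the transitive monodromy group $\Mon P$.

Fix $t_0\in B$ over a point of large modulus. Choose standard loops $g_j$ around the points $c_j$, with permutations $s_j$, so that $s_1\cdots s_r$ is the monodromy at infinity. A path $\gamma'$ in $X\setminus P^{-1}(t_0)$ from $x_*$ to $x_*$, $a$ or $b$ is carried by isotopy to a path $\gamma'_t$ in $X\setminus P^{-1}(t)$, for every $t\in B$. In this way the coefficients of $H_{\gamma'}$ extend to $B$.

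For $t\in B$ we compare \eqref{w} with a Fuchsian equation
\begin{equation}\label{fuchs}
\frac{dw}{dx}=\e\sum_k\frac{A_k(w,t)}{x-x_k(t)},
\end{equation}
whose holonomy along $\gamma'_t$ we denote by $F_{\gamma',t}$. Below, a prime on a series means $\partial=\partial/\partial z$, and $[f,h]=fh'-f'h$.

\begin{lemma}\label{model}
There are unique power series $A_k(z,t)$ in $\e$, and in case {\rm(P)} also $\beta_a(z,t)$, $\beta_b(z,t)$, with coefficients holomorphic on $B\times B$, such that $H_{\gamma'}=F_{\gamma',t}$ for all loops $\gamma'$ at $x_*$, and $H_{\gamma'}=F_{\gamma',t}+\beta_e(F_{\gamma',t},t)$ for all paths from $x_*$ to $e\in\{a,b\}$. They satisfy
\begin{gather}
A_i=\partial\bigl(Q(x_i(z))\bigr)+O(\e)\quad(1\le i\le n),\qquad \beta_e=O(\e),\label{first}\\
A_k(gz,gt)=A_{g(k)}(z,t),\qquad \beta_e(gz,gt)=\beta_e(z,t),\label{equiv}
\end{gather}
where $g(0)=0$, and
\begin{equation}\label{schl}
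d_tA_i=\e\sum_{k\ne i}[A_i,A_k]\,d\log\frac{x_i-x_k}{x_*-x_k},\qquad
d_t\beta_e=-\e(1+\beta_e')\sum_kA_k\,d\log\frac{e-x_k}{x_*-x_k}.
\end{equation}
In \eqref{schl} the roots are functions of $t$, and $i=0$ is allowed in case {\rm(L)}.
\end{lemma}

\begin{proof}
Fix $t$. The fundamental group is free on simple loops around the points $x_k$. In the holonomy of \eqref{fuchs} along the $k$-th loop, the coefficient of $\e^{\nu+1}$ is $2\pi\ii$ times the coefficient of $\e^\nu$ in $A_k$, plus an expression in earlier coefficients. So the $A_k(\cdot,t)$ exist and are unique. One path to $e$ then determines $\beta_e$, which serves for all such paths. Taking residues in \eqref{w} gives \eqref{first}. A deck transformation renumbers the roots and changes the paths by an automorphism which is the same for $z$ and for $t$. Hence \eqref{equiv} follows from uniqueness.

Now solve \eqref{schl} order by order in $\e$, with the initial values just found at $t=t_0$. Put $\eta_k=d\log\frac{x-x_k(t)}{x_*-x_k(t)}$. The integrability condition for $dw=\e\sum A_k(w,t)\eta_k$ is
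\[
\sum_k d_tA_k\wedge\eta_k+\e\sum_{k,m}A_kA_m'\,\eta_k\wedge\eta_m=0.
\]
The coefficient of $dx\wedge dt$ on the left is rational in $x$, vanishes at infinity, and has at most simple poles at the $x_k(t)$. The first equations in \eqref{schl}, which are the Schlesinger equations \cite{Sch}, say that its residues vanish. So the condition holds.

Since all $\eta_k$ vanish on $x=x_*$, it follows that $F=F_{\gamma',t}$ is independent of $t$ if $\gamma'$ is a loop. If $\gamma'$ ends at $e$, then $d_tF=\e\sum A_k(F,t)\eta_k|_{x=e}$, and the second equation in \eqref{schl} says that $F+\beta_e(F,t)$ is independent of $t$. By uniqueness, the solution of \eqref{schl} is the required family.
\end{proof}

\subsection{Relations among the residues}

Let $\mathcal R$ be the ring of power series in $\e$ whose coefficients are differential polynomials, over $\C$, in indeterminates corresponding to the $A_k$ and $\beta_e$. For $f\in\mathcal R$, write $f(z,t)$ for the result of substituting the series of Lemma \ref{model}. The ideal
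\[
J_t=\{f\in\mathcal R: f(z,t)=0\text{ for all }z\}
\]
is $\e$-adically closed, and $\e f\in J_t$ implies $f\in J_t$.

Let $Z$ be the compact Riemann surface of the field $\C(x_1,\dots,x_n)$. The functions under the logarithms in \eqref{schl} are meromorphic on $Z$. Choose a basis $\varphi_\nu$ of the multiplicative group they generate modulo constants. Then \eqref{schl} takes the form
\begin{equation}\label{Om}
d_tf(z,t)=\e\,(\Omega f)(z,t),\qquad \Omega=\sum_\nu\delta_\nu\,d\log\varphi_\nu(t),
\end{equation}
where the $\delta_\nu$ are derivations of $\mathcal R$ commuting with $\partial$. The divisors of the $\varphi_\nu$ are linearly independent. So the span $\dd_1$ of the $\delta_\nu$ is also spanned by the residues $\Res_\xi\Omega$, $\xi\in Z$.

\begin{lemma}\label{ideal}
The ideal $J=J_t$ does not depend on $t$, and $\dd_1J\subset J$.
\end{lemma}

\begin{proof}
Put $J=J_{t_0}$. Let $\dd_m$ be spanned by the brackets of $m$ elements of $\dd_1$, and let $\dd=\prod_{m\ge1}\e^m\dd_m$. Successive integration of \eqref{Om} gives $f(z,t)=(T_tf)(z,t_0)$, where $T_t=1+\e\int\Omega+\cdots$ is the series of iterated integrals of $\e\Omega$ from $t_0$ to $t$. The logarithm of such a series is a Lie series \cite{Chen}, so $T_t\in\exp\dd$. Clearly $J_t=T_t^{-1}J$.

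Let $\xi\in Z$ be a pole of $\Omega$, and let $g$ correspond to a loop in $Z$ around $\xi$. Then $g$ fixes all the roots, so $J_{gt_0}=J$ by \eqref{equiv}. Thus $T=T_{gt_0}$ preserves $J$. Modulo any power of $\e$, the element $T^\nu f$ is a polynomial in $\nu$ whose linear coefficient is $(\log T)f$. Since $J$ is closed, it is preserved by
\[
\log T=2\pi\ii\,\e\Res_\xi\Omega+O(\e^2)\in\dd .
\]
Linear combinations of brackets of these elements have arbitrary leading terms in every $\e^m\dd_m$. By successive approximation, $\dd J\subset J$. Both statements follow.
\end{proof}

We call a cycle $l$ of $s_j$, possibly of length one, a \emph{cluster of color} $j$, and we put
\[
G_l=\frac1{|l|}\sum_{i\in l}A_i .
\]
Let $\xi_j\in Z$ be the point over $c_j$ determined by the loop $g_j$, and let $N_j$ be the order of $s_j$. At $\xi_j$ the difference $x_i-x_k$ has order $N_j/|l|$ if $i\ne k$ lie in the same cluster $l$ of color $j$, and order zero otherwise. Hence $D_j=-N_j^{-1}\Res_{\xi_j}\Omega$ satisfies
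\begin{equation}\label{D}
D_jA_i=[G_l,A_i]\qquad(i\in l,\ l\text{ of color }j).
\end{equation}
In case (P), for $c_j=P(a)$, let $l_a\ne l_b$ be the clusters of roots tending to $a$ and to $b$. The same computation gives $D_j\beta_e=(1+\beta_e')G_{l_e}$.

In case (L), let $I$ be the set of those $i\ge1$ for which $x_i(t)\to0$ as $t$ goes from $t_0$ to infinity along a ray. It is one of the two cycles of $s_1\cdots s_r$.

\begin{lemma}\label{rel}
In case {\rm(P)} we have $G_{l_a}=G_{l_b}$. In case {\rm(L)} we have $A_0+\sum_{i\in I}A_i=0$.
\end{lemma}

\begin{proof}
Let $t$ go to infinity along the ray. The paths $\gamma$ and $\alpha$ need not be deformed.

In case (L), the series $F_{\gamma,t}(z)-z$ is the value at $(z,t)$ of an element of $\mathcal R$, whose numerical coefficients are iterated integrals of the forms $dx/(x-x_k(t))$. This element lies in $J_t=J_{t_0}$. So \eqref{fuchs} still has trivial holonomy along $\gamma$ if its numerators are frozen at $A_k(w,t_0)$. As $t\to\infty$, the frozen equation converges uniformly on $\gamma$ to $dw/dx=\e E(w,t_0)/x$, where $E=A_0+\sum_{i\in I}A_i$. The holonomy of this equation is $z+2\pi\ii\,\e E$ plus terms of higher order in $\e$ than $\e E$. Hence $E\in J$.

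In case (P) we have $H_\alpha=H_{\alpha\gamma}$. Therefore
\[
F_{\alpha,t}+\beta_a(F_{\alpha,t},t)-F_{\alpha\gamma,t}-\beta_b(F_{\alpha\gamma,t},t)
\]
is given by an element of $J_t=J_{t_0}$. Freeze the $A_k$ and $\beta_e$ at $t_0$ and let $t\to\infty$. All the poles go to infinity, so both holonomies tend to the identity, and $\beta_a-\beta_b\in J$. Applying $D_j$ with $c_j=P(a)$ gives $(1+\beta_a')(G_{l_a}-G_{l_b})=0$.
\end{proof}

\subsection{The field generated by the residues}

Let $\kk=\bigcup_\nu\C((\e^{1/\nu}))$, an algebraically closed field. Let $K$ be the field generated over $\kk$ by the series $A_k(z,t)$ and all their $z$-derivatives. Its elements are quotients of Puiseux series in $\e$ with coefficients holomorphic on $B\times B$.

A differential relation over $\kk$ among the $A_k$ splits, according to the fractional parts of the exponents of $\e$, into elements of $J$ multiplied by powers of $\e$. So Lemma \ref{ideal} has two consequences.

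First, setting $t=t_0$ is injective on $K$, and hence the constants of $\partial$ in $K$ are $\kk$. In particular, for $f\ne0$,
\begin{equation}\label{comm}
[h,f]=0\iff h\in\kk f .
\end{equation}
Second, the elements of $\dd_1$, including the $D_j$, act on $K$ as $\kk$-linear derivations commuting with $\partial$, and \eqref{Om} holds on $K$.

By \eqref{equiv}, the substitutions $f\mapsto f(gz,gt)$ give an action of $\Mon P$ on $K$ which commutes with $\partial$ and permutes the $A_i$. The automorphism $s_j$ commutes with $D_j$. We write $\pi_j$ for the average of the powers of $s_j$. Thus $\pi_jA_i=G_l$ and $D_jG_l=0$ if $l\ni i$ has color $j$.

\begin{lemma}\label{dist}
The elements $A_1,\dots,A_n$ are distinct and nonzero.
\end{lemma}

\begin{proof}
If $A_i=A_k$, then $Q(x_k)-Q(x_i)$ is a constant $c$ by \eqref{first}. Take $g\in\Mon P$ with $g(i)=k$. It sends $Q(x_i)$ to $Q(x_i)+c$ and has finite order, so $c=0$. Since $\C(P,Q)=\C(x)$, we get $x_i=x_k$. Finally, if one $A_i$ vanished, all would vanish by transitivity.
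\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Plan of the proof}

We call the indices $1,\dots,n$ \emph{points}. A \emph{relation} is a vector $\sigma\in\kk^n$ with $\sum\sigma_iA_i=0$. A \emph{block} of color $j$ is the union of all clusters of color $j$ having a given mean $G_l$.

For a cluster $l$ of color $j$ with $G_l\ne0$, put
\[
S_l=\{f\in K:\ D_jf=[G_l,f],\ \ \dim_\kk\kk[D_j]f<\infty\}.
\]
If $G_l=0$, put $S_l=0$. The space $S_l$ contains $G_l$ and is stable under $s_j$.

We first show that the part of a relation lying in one block is either $s_j$-invariant or belongs to $S_l$. We then show that, in the second case, every $D_{j'}$ acts on $S_l$ as the bracket with a single element. These two facts forbid certain supports of relations. Finally, we obtain a forbidden relation from Lemma \ref{rel}, separately in the cases (P) and (L).

\subsection{Lemmas on the spaces $S_l$}

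In this subsection we fix a color $j$ and write $s,D,\pi$ for $s_j,D_j,\pi_j$.

Suppose that $G=G_l\ne0$, and put $E=G^{-1}S_l$. The space $E$ consists of the $h\in K$ such that $Dh=Gh'$ and $\kk[D]h$ is finite-dimensional. It is the direct sum of the generalized eigenspaces $E_\lambda$ of $D$. Each nonzero $E_\lambda$ contains only one line of eigenvectors, since the ratio of two eigenvectors is killed by $\partial$. The automorphism $s$ has finite order and commutes with $D$, so each of its eigenspaces in $E_\lambda$ contains this line. Since $1\in E_0$, we conclude that
\begin{equation}\label{scalar}
s\text{ acts on each }E_\lambda\text{ by a root of unity, and on }E_0\text{ trivially.}
\end{equation}

\begin{lemma}\label{sep}
Let $\sigma$ be a relation, let $\Gamma$ be the block of a cluster $l$ of color $j$, and put $f=\sum_{i\in\Gamma}\sigma_iA_i$. If $sf\ne f$, then $G_l\ne0$ and $f\in S_l$.
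\end{lemma}

\begin{proof}
Split the relation according to the blocks of color $j$:
\[
f_0+f_1+\dots+f_m=0.
\]
Here $f_1,\dots,f_m$ correspond to the distinct nonzero means $G_1,\dots,G_m$, and $f_0$ corresponds to the mean $0$, if it occurs. By \eqref{D}, $Df_0=0$ and $Df_\mu=[G_\mu,f_\mu]$. So the elements $\wt f_\mu=Df_\mu$, $1\le\mu\le m$, satisfy
\[
\sum_\mu\wt f_\mu=0,\qquad \partial\wt f_\mu=G_\mu^{-1}(D+G_\mu')\wt f_\mu .
\]
The field $K_0=\ker D$ contains the $G_\mu$ and is stable under $\partial$. By induction, $\partial^\nu\wt f_\mu=M_{\nu\mu}(D)\wt f_\mu$, where $M_{\nu\mu}$ is a polynomial over $K_0$ of degree $\nu$ with leading coefficient $G_\mu^{-\nu}$. Hence
\[
\sum_{\mu=1}^mM_{\nu\mu}(D)\wt f_\mu=0,\qquad 0\le\nu<m.
\]
The determinant of this system over the commutative ring of polynomials in $D$ over $K_0$ is nonzero, because its leading coefficient is the Vandermonde determinant of the $G_\mu^{-1}$. It annihilates every $\wt f_\mu$.

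Thus, for $h=f_\mu/G_\mu$, the elements $h,Dh,\dots,D^\nu h$ are linearly dependent over $K_0$ for some $\nu$, and their Wronskian with respect to $D$ vanishes. But $D^ih=(G_\mu\partial)^ih$ for all $i$, so this is also their Wronskian with respect to $G_\mu\partial$, whose field of constants is $\kk$. Therefore they are linearly dependent over $\kk$. This proves the lemma if $G_l\ne0$.

By \eqref{scalar}, each $(1-\pi)f_\mu$ with $\mu\ge1$ is a sum of generalized eigenvectors of $D$ with nonzero eigenvalues. The same is then true of $(1-\pi)f_0$, which is killed by $D$. So $(1-\pi)f_0=0$, and the case $G_l=0$ does not occur.
\end{proof}

\begin{lemma}\label{rigid}
Suppose that $l$ has color $j$ and that $s$ acts non-trivially on $S_l$. Then for every color $j'$ there is $Y\in K$ such that $D_{j'}f=[Y,f]$ for all $f\in S_l$.
\end{lemma}

\begin{proof}
By \eqref{scalar}, there is a nonzero $u\in E$ with
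\[
Du=Gu'=\lambda u,\qquad su=\zeta u,\qquad \lambda\ne0,\quad\zeta\ne1.
\]
We claim that every element of $E$ is algebraic over $\kk(u)$.

Let $h\in E_\mu$ be an eigenvector. If $\dim E_\mu>1$, choose $h_1\in E_\mu$ with $(D-\mu)h_1=h$. Then $\tau=h_1/h$ satisfies $D\tau=G\tau'=1$, and $s\tau=\tau$ by \eqref{scalar}. Let $\omega$ be either of the forms
\[
\mu\,\frac{du}u-\lambda\,\frac{dh}h,\qquad \frac{du}u-\lambda\,d\tau
\]
on $B\times B$; the second is defined only if $\dim E_\mu>1$. For a derivation $\delta$, let $\omega(\delta)$ be the same expression with $\delta$ in place of $d$. Then $\omega(\partial)=\omega(D)=0$. For $\delta\in\dd_1$ we have $\partial(\omega(\delta))=\delta(\omega(\partial))=0$, so $\omega(\delta)\in\kk$. By \eqref{Om},
\[
\omega=\e\sum_\nu\omega(\delta_\nu)\,d\log\varphi_\nu(t)
\]
is a logarithmic form on $Z$ with coefficients in $\kk$. Its residue at $\xi_j$ is $-\e N_j\,\omega(D)=0$.

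Outside an analytic hypersurface in $B\times B$, all coefficients of $u^{\pm1}$, $h^{\pm1}$ and $\tau$ are holomorphic. Join a point $(z,t)$ to $(g_jz,g_jt)$ by a path avoiding this hypersurface. Write $u$ as its leading term in $\e$ times a series with constant term $1$. The second factor has the same value at both ends of the path, while the first is multiplied by $\zeta$. Treating $h$ in the same way, we get
\[
\int\frac{du}u=2\pi\ii\,a_u,\qquad\int\frac{dh}h=2\pi\ii\,a_h,\qquad\int d\tau=0,
\]
with $a_u\in\Q\setminus\Z$ and $a_h\in\Q$. The path, followed by its translates under $g_j,\dots,g_j^{N_j-1}$, projects to a loop around $\xi_j$ in $Z$. Hence $N_j\int\omega=0$.

For the second form this gives $a_u=0$, which is false. So $E_\mu=\kk h$. For the first form it gives $\mu/\lambda=a_h/a_u\in\Q$. So some positive power of $h$ is a constant multiple of an integer power of $u$. The claim follows.

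Put $Y=D_{j'}u/u'$. The derivation $D_{j'}-Y\partial$ kills $\kk(u)$, and hence it kills $E$. From $G=\lambda u/u'$ and $D_{j'}u'=(Yu')'$ we get $D_{j'}G=[Y,G]$. Therefore $D_{j'}(Gh)=[Y,Gh]$ for all $h\in E$.
\end{proof}

\subsection{Lemmas on the graph of $P$}

Let $\Lambda$ be the bipartite graph whose vertices are the points and the clusters, each point being joined to the clusters containing it. It is connected, since $\Mon P$ is transitive. By the Riemann--Hurwitz formula, the sum of $|l|-1$ over all clusters is $n-1$ in case (P) and $n$ in case (L). So $\Lambda$ is a tree in case (P), and has exactly one circuit in case (L).

Let $e_1,\dots,e_n$ be the standard basis of $\kk^n$. In case (L), orient the circuit. For a cluster $l$ on it, let $i(l)$ and $i'(l)$ be the preceding and the following point, and put
\[
\rho_j=\sum_l\bigl(e_{i(l)}-e_{i'(l)}\bigr),
\]
where the sum is over the clusters of color $j$ on the circuit.

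Let $V$ be the $\kk$-span of $A_1,\dots,A_n$, and put $V_j=(1-s_j)V=(1-\pi_j)V$.

\begin{lemma}\label{direct}
a) The sum of the spaces $V_j$ is direct.

b) Two distinct points lie in a common block for at most one color.

c) In case {\rm(L)}, every $\rho_j$ is a relation.
\end{lemma}

\begin{proof}
The space $(1-s_j)\kk^n$ consists of the vectors with zero sum on each cluster of color $j$. So the kernel of the summation map
\[
\bigoplus_j(1-s_j)\kk^n\longrightarrow\kk^n
\]
is $H_1(\Lambda,\kk)$. It is zero in case (P), and is spanned by $(\rho_1,\dots,\rho_r)$ in case (L). The relations form a $\Mon P$-submodule $\mathcal K$, and $\kk^n\cong\mathcal K\oplus V$ by Maschke's theorem. The kernel splits accordingly, and a) says that its $V$-part is zero. This proves a) in case (P).

In case (L), the sum $\sum_{i\in I}A_i=-A_0$ is invariant under $\Mon P$. Averaging shows that $\sigma=\sum_{i\in I}e_i-\frac{|I|}n\sum_{i=1}^ne_i$ is a relation. It is fixed by $s_1\cdots s_r$, so
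\[
\sum_j(1-s_j)\,s_{j+1}\cdots s_r\,\sigma=0 .
\]
The terms do not all vanish, since otherwise $\sigma$ would be fixed by every $s_j$. So the one-dimensional kernel coincides with its $\mathcal K$-part. This proves a) and c).

If $i\ne i'$ lie in one block of color $j$, then $A_i-A_{i'}$ is a nonzero element of $V_j$. So b) follows from a).
\end{proof}

\begin{lemma}\label{pair}
Let $i\ne i'$ be points of a cluster $l$ of color $j$, with $A_i,A_{i'}\in S_l$. Suppose that $s_{j'}$ moves $i$ for some $j'\ne j$. Then $s_{j'}$ fixes $i'$, and $\pi_{j'}A_i=\kappa A_{i'}$ with $\kappa\in\kk$, $\kappa\ne1$.
\end{lemma}

\begin{proof}
Write $\pi=\pi_{j'}$. By Lemma \ref{rigid} and \eqref{D}, there is $Y$ with $[\pi A_i-Y,A_i]=[\pi A_{i'}-Y,A_{i'}]=0$. By \eqref{comm},
\[
C:=\pi A_i-\pi A_{i'}=\lambda A_i+\mu A_{i'}
\]
for some $\lambda,\mu\in\kk$. By Lemma \ref{direct}\,b), $C\ne0$. Applying $1-\pi$ gives
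\[
\lambda(1-\pi)A_i+\mu(1-\pi)A_{i'}=0.
\]
Suppose that $\lambda\ne0$. Then the nonzero element $f=(1-\pi)A_i$ is a multiple of $(1-\pi)A_{i'}$. Hence $D_{j'}f=[\pi A_i,f]=[\pi A_{i'},f]$, so $C\in\kk f$. As $\pi C=C$ and $\pi f=0$, this is impossible.

Thus $\lambda=0$, $\mu\ne0$ and $\pi A_{i'}=A_{i'}$. So $s_{j'}$ fixes $i'$, and we may take $\kappa=1+\mu$.
\end{proof}

We call a cluster \emph{inner} if at least two of its points belong to clusters of other colors having length greater than one.

\begin{lemma}\label{inner}
Let $l$ be an inner cluster and $m\in l$.

a) $A_m\notin S_l$.

b) There is no relation whose support meets the block of $l$ exactly in $\{m\}$.
\end{lemma}

\begin{proof}
Let $j$ be the color of $l$. Let $i\ne i'$ be points of $l$ moved by $s_{j'}$ and $s_{j''}$ respectively, where $j',j''\ne j$. Suppose that $A_m\in S_l$. Then $G_l\ne0$, and $A_i,A_{i'}\in S_l$ because $S_l$ is stable under $s_j$. By Lemma \ref{pair}, $j'\ne j''$ and
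\[
(1-\kappa)A_{i'}=(A_{i'}-A_i)+(1-\pi_{j'})A_i\in V_j+V_{j'},\qquad\kappa\ne1.
\]
So both $A_{i'}$ and $A_i$ lie in $V_j+V_{j'}$. By symmetry they also lie in $V_j+V_{j''}$. By Lemma \ref{direct}\,a), $A_i\in V_j$. Then $G_l=\pi_jA_i=0$, a contradiction.

Part b) follows from a) and Lemma \ref{sep}.
\end{proof}

\subsection{Proof of Theorem \ref{main} in the case (P)}

By Lemma \ref{rel}, the clusters $l_a$ and $l_b$ lie in one block. By Lemma \ref{dist} they cannot both have length one, so we may assume that $|l_a|\ge2$. Let
\[
l_a,\ i,\ l,\ i',\ \dots,\ l_b
\]
be the path joining them in the tree $\Lambda$. The color of $l$ differs from that of $l_a$, so $i'\notin l_b$ by Lemma \ref{direct}\,b). Hence the vertex following $i'$ is a cluster containing a further point of the path, and $l$ is inner.

The relation $G_{l_a}-G_{l_b}=0$ has support $l_a\cup l_b$. By Lemma \ref{direct}\,b), this support meets the block of $l$ exactly in $\{i\}$. This contradicts Lemma \ref{inner}\,b). \qed

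\subsection{Proof of Theorem \ref{main} in the case (L)}

All clusters on the circuit are inner. By Lemma \ref{direct}\,b), there are at least three of them.

\medskip\noindent\emph{Step 1. If a cluster $l'$ meets a cluster $l\ne l'$ on the circuit, then $l'$ is a whole block.} Otherwise $G_{l'}=G_{l''}$ for another cluster $l''$ of the same color. By Lemma \ref{direct}\,b), the support of this relation meets the block of $l$ only in the common point of $l$ and $l'$. This contradicts Lemma \ref{inner}\,b).

In particular, every cluster $l$ on the circuit is a block. Applying Lemma \ref{sep} to $\rho_j$, where $j$ is the color of $l$, we get
\begin{equation}\label{diff}
G_l\ne0,\qquad A_{i(l)}-A_{i'(l)}\in S_l.
\end{equation}
Now fix a cluster $l$ of color $j$ on the circuit, and put $i=i(l)$, $i'=i'(l)$. Let $l_1\ne l$ be the other cluster of the circuit containing $i$, and let $l_2\ne l$ be the other neighbor of $l_1$ among the clusters of the circuit.

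\medskip\noindent\emph{Step 2. The points of $l\setminus\{i,i'\}$ are fixed by all $s_{j'}$ with $j'\ne j$.} Suppose that such a point $m$ lies in a cluster $l'$ of color $j'\ne j$ together with a point $m'\ne m$. The edge joining $m$ to $l$ is not on the circuit, so removing it separates $m,l',m'$ from the circuit. Hence $m$ is the only point of $l'$ that lies in a cluster of the circuit.

Choose $\nu$ with $s_j^\nu(i)=m$. The support of the relation $s_j^\nu\rho_j$ lies in clusters of the circuit, and it meets the block $l'$ exactly in $\{m\}$. By Lemma \ref{sep}, $A_m\in S_{l'}$, and so $A_{m'}\in S_{l'}$. Lemma \ref{pair}, applied to $l'$, gives $G_l=\kappa A_{m'}$. The support of this relation meets the block $l_1$ exactly in $\{i\}$, contrary to Lemma \ref{inner}\,b).

\medskip\noindent\emph{Step 3.} Write $i'=s_j^d(i)$. By \eqref{diff}, the space $S_l$ contains $A_m-A_{s_j^d(m)}$ for all $m\in l$, and it also contains $G_l$. If $s_j^d$ were transitive on $l$, this would give $A_i\in S_l$, contrary to Lemma \ref{inner}\,a). So we can choose $m\in l$ outside the $s_j^d$-orbit of $i$. Put
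\[
U=A_m-A_{s_j^d(m)},\qquad L=\frac12\sum_{k\in l\setminus\{i,i'\}}A_k .
\]
Then $U$ is a nonzero element of $S_l$, and
\[
A_i+L=\tfrac12\bigl(|l|G_l+A_i-A_{i'}\bigr)\in S_l .
\]
Let $j'$ be the color of $l_1$. By Step 2, both $U$ and $L$ are fixed by $s_{j'}$ and killed by $D_{j'}$. So the element $Y$ of Lemma \ref{rigid} satisfies $[Y,U]=0$, that is, $Y=\kappa U$ with $\kappa\in\kk$. Therefore
\begin{equation}\label{last}
[G_{l_1},A_i]=D_{j'}(A_i+L)=\kappa\,[U,A_i+L].
\end{equation}
The left side is nonzero by \eqref{comm}, because $G_{l_1}$ is nonzero and fixed by $s_{j'}$, whereas $A_i$ is not fixed. Thus $\kappa\ne0$. Applying $\pi_{j'}$ to \eqref{last} gives $[U,G_{l_1}+L]=0$, so
\[
G_{l_1}+L\in\kk U .
\]
This is a relation whose support contains $l_1$ and is contained in $l_1\cup(l\setminus\{i,i'\})$. The block $l_2$ contains exactly one point of $l_1$ and, by Step 2, no point of $l\setminus\{i,i'\}$. This contradicts Lemma \ref{inner}\,b), and the proof is complete. \qed

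\begin{remark}\label{rem}
For the equation $y'=py^2+\e qy^m$ with $m\ge3$, the right side of \eqref{w} becomes $-\e Q'(w-P)^{2-m}$. The equality $Q(a)=Q(b)$ now comes from the coefficient of $\e z^{2-m}$, and the leading term in \eqref{first} becomes a fixed nonzero multiple of $\partial^{m-2}\bigl(Q(x_i(z))\bigr)$. In the proof of Lemma \ref{dist}, the difference $c$ is then a polynomial in $z$. It is still fixed by $\Mon P$, and so it still vanishes. Nothing else changes. Hence Theorems \ref{t1}, \ref{t2} and \ref{t3}\,a) hold for every $m\ge3$.
\end{remark}

\section{Proof of Theorem \ref{t3}\,b)}

Let $P=x^3$ and $Q=x^{-2}$, where $x=e^{\ii\theta}$. Condition \eqref{cc} would force $\oint P^2Q^2\,dQ$ to vanish, but this integral equals $-4\pi\ii$.

Now fix $\e$, and put
\[
u=1/y,\qquad v=xu,\qquad h=u^2+2\e x^{-2}.
\]
Equation \eqref{par} reads $u\,du+u\,dP+\e\,dQ=0$, that is, $dh=-3v\,d(x^2)$. Also $hx^2=v^2+2\e$. Eliminating $x^2$ gives
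\begin{equation}\label{ex}
\frac{dh}{dv}=-\frac{6v^2h}{h^2-3v(v^2+2\e)} .
\end{equation}
Let $u_0=u(0)$ be large. In the domain $|v|<2|u_0|$, $|h-u_0^2|<|u_0|^2/2$, the right side of \eqref{ex} is holomorphic and bounded independently of $u_0$. So the solution $h=\phi(v)$ with $\phi(u_0)=u_0^2+2\e$ is holomorphic in the whole disc $|v|<2|u_0|$, and $\phi'=O(1)$ there.

For $0\le\theta\le2\pi$ we have $u(\theta)=u_0+O(1)$. Hence the point $(v(\theta),h(\theta))$ stays in the above domain, and therefore on the graph of $\phi$. For $u_1=u(2\pi)$ this gives
\[
(u_1+u_0)(u_1-u_0)=\phi(u_1)-\phi(u_0)=O(|u_1-u_0|).
\]
Since $|u_1+u_0|$ is large, $u_1=u_0$. Thus \eqref{par} has a center for every $\e$. \qed

\medskip
In the variables $x^3y$ and $x^{-2}y^2$ this example is a Lotka--Volterra system with a resonant saddle. The integrability of such saddles has been studied by monodromy methods in \cite{CR}.

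\end{document}
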